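\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\wh}{\widehat}
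\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\title[Finitary classification and rigidity]{Finitary classification and rigidity of uniform tracial Cartan pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37A20; Secondary 37B05, 46L05}
\keywords{Cartan subalgebras, uniform tracial completion, finitary orbit equivalence, small boundary property, mean dimension}
\begin{document}
\begin{abstract}
For free minimal actions of countably infinite amenable groups with the
small boundary property, every affine homeomorphism between the simplexes
of invariant measures is induced by a finitary orbit equivalence. This is a
homeomorphism, with continuous cocycles, between dense $G_\delta$ sets that
are conull for all invariant measures. We also extend the classification of
the completed Cartan pairs to actions with finite orbits. Without small
boundaries, every countably infinite amenable group has a free minimal
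action, with Poulsen simplex and arbitrarily small mean dimension, whose
completed Cartan pair determines the group.
\end{abstract}
\maketitle
\raggedbottom

\section{Introduction}

By the theorems of Dye~\cite{Dye} and Ornstein--Weiss~\cite{OW}, the free
ergodic probability-preserving actions of countably infinite amenable groups
form a single orbit equivalence class. The Connes--Feldman--Weiss
theorem~\cite{CFW} gives the corresponding uniqueness of Cartan subalgebras.
Hamachi and Keane~\cite{HK} found that for odometers the orbit equivalence
can be made continuous off a null set. Del Junco and \c Sahin~\cite{dJS}
proved this for homeomorphisms of Polish spaces with one given nonatomic
ergodic measure. In the topological category, minimal Cantor actions of
$\Z^d$ are orbit equivalent exactly when some homeomorphism matches their
invariant measures~\cite{GPS,GMPS}.

Elliott and Niu~\cite[Theorem~1.1 and Corollary~1.3]{TC} recently proved a
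version of Dye's theorem that holds for all invariant measures at once. For
free minimal actions of amenable groups with the small boundary property,
they lift every affine homeomorphism of the simplexes to an isomorphism of
the uniformly completed Cartan pairs, and to a Borel orbit equivalence.
In~\cite[Theorems~B and~E]{UR} they extend this to amenable relations with
small boundaries and infinite classes. Their orbit equivalences are regular
in a uniform $L^2$ sense. We show that they can be chosen continuous. We then
remove the assumption of infinite classes, and show that without small
boundaries the completed pair can remember the acting group.

Groups are countable, spaces are compact and metrizable, and actions are
continuous. A \emph{system} is a triple $(\Gamma,X,K)$, where $K$ is a
nonempty closed face of the simplex $M_\Gamma(X)$ of invariant probability
measures. When only an action is named, $K=M_\Gamma(X)$. A Borel set is
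\emph{null} if every $\mu\in K$ vanishes on it. The action has the
\emph{small boundary property} if the open sets with null boundary form a
base. For a free action of an amenable group, $(D^u,A^u)$ is the uniform
tracial completion of the pair $\mathrm C(X)\subset\mathrm C(X)\rtimes_r\Gamma$.

A \emph{finitary orbit equivalence} between two systems, implementing an
affine homeomorphism $H:K_1\to K_2$, is a homeomorphism
$\theta:X_1^0\to X_2^0$ between invariant conull $G_\delta$ sets such that
\[
 \theta(\Gamma_1x)=\Gamma_2\theta(x),\qquad \theta_*\mu=H\mu\quad(\mu\in K_1),
\]
and such that the cocycles are locally constant. The last condition means
that, for $g\in\Gamma_1$, each point of $X_1^0$ has a neighbourhood in $X_1^0$
on which $\theta g=h\theta$ for a single $h\in\Gamma_2$, and likewise for
$\theta^{-1}$.

\begin{thm}\label{thm:main}
Let $\Gamma_i\curvearrowright X_i$, $i=1,2$, be free minimal actions of
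countably infinite amenable groups with the small boundary property. Every
affine homeomorphism $H:M_{\Gamma_1}(X_1)\to M_{\Gamma_2}(X_2)$ is implemented
by a finitary orbit equivalence between dense $G_\delta$ sets. This map
induces an isomorphism $(D_1^u,A_1^u)\to(D_2^u,A_2^u)$ implementing $H$.
\end{thm}

\begin{cor}\label{cor:cantor}
A free minimal action of a countably infinite amenable group is finitarily
orbit equivalent to a Cantor minimal $\Z$-system if and only if it has the
small boundary property.
\end{cor}

Theorem~\ref{thm:main} is a case of a classification that assumes neither
freeness, minimality, nor infinite orbits. Call a system \emph{tame} if:
\begin{enumerate}
\item[(S)] the open sets with null boundary form a base;
\item[(R)] each set $\Fix(g)=\{x:gx=x\}$ agrees with an open set modulo a null set;
\item[(A)] the orbit relation is $\mu$-hyperfinite for every $\mu\in K$.
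\end{enumerate}
Condition (R) holds for free actions, and (A) holds for amenable
groups~\cite{OW,CFW}. Every system has a completed pair $(D^K,A^K)$, recalled
in Section~\ref{sec:prelim}. For ergodic $\mu$, let
$n(\mu)\in\{1,2,\ldots,\infty\}$ be the cardinality of $\mu$-almost every
orbit. A Borel set $P$ is a \emph{Jordan set} if both $P$ and its complement
agree with open sets modulo null sets. Write $\wh P(\mu)=\mu(P)$, and let
$\Sigma(\cJ)$ be the set of functions $\wh P$ with $P$ a Jordan set.

\begin{thm}\label{thm:general}
Let $(\Gamma_i,X_i,K_i)$, $i=1,2$, be tame, and let $H:K_1\to K_2$ be an
affine homeomorphism.
\begin{enumerate}
\item $H$ is implemented by an isomorphism of the completed pairs if and only
if $n(H\mu)=n(\mu)$ for every ergodic $\mu\in K_1$.
\item $H$ is implemented by a finitary orbit equivalence if and only if
$\Sigma(\cJ_1)=\Sigma(\cJ_2)\circ H$. This holds for every $H$ if, in each
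system, the measures in $K_i$ are nonatomic and have a common support.
\end{enumerate}
\end{thm}

The case $n\equiv\infty$ of (i) is due to Elliott and Niu~\cite{UR}. For a
$\Z$-action with a single nonatomic ergodic measure, (ii) is the compact case
of~\cite{dJS}. Finite and infinite orbits may be mixed in (i). For example,
the finitely supported permutations of $\mathbb N$ act tamely on
$\{0,1\}^{\mathbb N}$, and the point masses at the two fixed points are limits
of nonatomic ergodic measures.

On Cantor sets the same method, combined with the comparison theorem of
Glasner and Liu~\cite{GL}, gives the Giordano--Putnam--Skau theorem for all
amenable groups, up to a null meagre set.

\begin{thm}\label{thm:GPS}
Let $\Gamma_i\curvearrowright X_i$ be free minimal Cantor actions of countably
infinite amenable groups. Suppose that some homeomorphism carries
$M_{\Gamma_1}(X_1)$ onto $M_{\Gamma_2}(X_2)$. Then there is a homeomorphism
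$X_1\to X_2$, with the same effect on invariant measures, that restricts to a
finitary orbit equivalence.
\end{thm}

We do not remove the exceptional set in Theorem~\ref{thm:GPS}. To our
knowledge, topological orbit equivalence for general amenable groups remains open.

It remains to consider the small boundary hypothesis. It cannot simply be
omitted, since one completion can contain two nonconjugate uniform Cartan
subalgebras~\cite[Remark~8.9]{UR}. One might still hope to classify all free
minimal actions by the simplex together with mean dimension, or at least to
model each of them by a $\Z$-action. Both hopes fail.

\begin{thm}\label{thm:rigid}
Every countably infinite amenable group $\Gamma$ has a free minimal action
for which $M_\Gamma(X)$ is the Poulsen simplex and the only projections in
$D^u$ are $0$ and $1$. Its mean dimension can be made infinite, or smaller than
any given positive number. For such an action,
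\[
 \mathcal N_{A^u}(D^u)/\,\mathcal U(D^u)\cong\Gamma,
\]
where $\mathcal N_{A^u}(D^u)$ is the unitary normalizer. Every uniform measure
orbit equivalence, in the sense of~\textup{\cite[Definition~6.6]{TC}}, onto a
free action of an amenable group $\Lambda$ satisfies
$\theta(gx)=\alpha(g)\theta(x)$ almost everywhere, for an isomorphism
$\alpha:\Gamma\to\Lambda$.
\end{thm}

\begin{cor}\label{cor:continuum}
The hyperfinite tracially complete $\mathrm C^*$-algebra over the Poulsen
simplex has continuum many pairwise nonconjugate uniform Cartan subalgebras,
all arising from free minimal actions of infinite mean dimension. Every
countably infinite abelian group occurs as the normalizer quotient of one of them.
\end{cor}

The classification is proved without AF models. We first find towers, and
exact matchings between sets with equal measures, inside a chosen Boolean
algebra of sets. We then intertwine the towers, as in the classical proofs of
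Dye's theorem~\cite{HIK,dJS}. The towers come from the removal of F\o lner
sets used in~\cite{CFW}; uniform hyperfiniteness for projections of the
completion was proved differently in~\cite[Theorem~A]{UR}. The integrality
condition at finite orbits is modelled on the Goodearl--Handelman description
of completed dimension groups~\cite{GH}.

For Theorem~\ref{thm:rigid} we force patterns to occur syndetically in
strongly irreducible subshifts, as in~\cite{FT,FSZ}. The new requirement is
that configurations can be joined by paths of bounded support. Brouwer's
theorem then excludes projections. A related phenomenon is Lindenstrauss's
minimal homeomorphism without nontrivial factors of finite entropy~\cite{Lin}.

Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:castles}
and~\ref{sec:intertwining} construct and intertwine the towers.
Section~\ref{sec:range} computes the invariants and proves
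Theorems~\ref{thm:main}, \ref{thm:general}, and~\ref{thm:GPS}.
Section~\ref{sec:rigid}, which is independent of these, proves
Theorem~\ref{thm:rigid}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Systems and completed pairs}

Let $(\Gamma,X,K)$ be a system with orbit relation $R$. Since $K$ is a closed
face, a probability measure on $M_\Gamma(X)$ with barycentre in $K$ is carried
by $K$. In particular, ergodic decompositions of measures in $K$ take place in
$K$. Until Section~\ref{sec:rigid}, Borel sets and maps are identified modulo
null sets. Countably many such identities become exact after one invariant
null set is discarded.

Let $L(R,\mu)$ be the von Neumann algebra of the measured relation, with
trace $\tau_\mu$. It is generated by $\mathrm C(X)$ and the canonical
unitaries $u_g$. On $\prod_{\mu\in K}L(R,\mu)$ put
$\norm a_{2,K}=\sup_\mu\tau_\mu(a^*a)^{1/2}$. Let $A^K$ consist of the
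$\norm\cdot_{2,K}$-limits of norm-bounded sequences from the
$\mathrm C^*$-algebra generated by $\mathrm C(X)$ and the $u_g$. Define $D^K$
in the same way from $\mathrm C(X)$ alone. Both are $\mathrm C^*$-algebras
closed under such limits~\cite[Section~2.1]{TC}. For a free action of an
amenable group they are $A^u$ and $D^u$. An isomorphism $\Theta$ of pairs
\emph{implements} $H$ if $\tau_{H\mu}\circ\Theta=\tau_\mu$ for all $\mu$.

\subsection{Three Boolean algebras}

Assume that the system is tame, and fix a countable base $\cU$ of open sets
with null boundary. Put
\[
 c(P)=\sup_{\mu\in K}\mu(P),\qquad d(P,Q)=c(P\mathbin\triangle Q).
\]
The Borel sets form a complete metric space for $d$, since a sequence with
summable increments converges to its limit superior. The letter $\cB$ denotes
any of the following:
\begin{enumerate}
\item the algebra $\cJ$ of Jordan sets;
\item its $d$-closure $\cP$;
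\item the algebra $\cC$ of clopen sets, used only for the actions of
Theorem~\ref{thm:GPS}, where we take $\cU=\cC$.
\end{enumerate}
Each is a $\Gamma$-invariant Boolean algebra containing $\cU$ and the sets
$\Fix(g)$.

For $P\in\cJ$, the functions $\wh P$ and $1-\wh P$ are lower semicontinuous.
Hence $\wh P$ lies in the space $\Aff(K)$ of continuous affine functions, and
the same follows for $P\in\cP$. Put $\Sigma(\cB)=\{\wh P:P\in\cB\}$. Dini's
theorem, applied to continuous functions increasing to the indicator of an
open representative, gives $1_P\in D^K$ for $P\in\cJ$, and hence for
$P\in\cP$. Compactness of $K$ also gives
\begin{equation}\label{eq:dini}
 c(P_n)\downarrow c\Bigl(\bigcap_nP_n\Bigr)
 \qquad\text{for decreasing }P_n\in\cB.
\end{equation}

\begin{lem}\label{lem:two-sided}
Let $\cB$ be $\cJ$ or $\cP$. If $P$ and $X\setminus P$ are both countable
unions of members of $\cB$, then $P\in\cB$.
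\end{lem}
\begin{proof}
For $\cJ$, both sets are open modulo null sets. For $\cP$, take members
$P_n\uparrow P$ and $Q_n\uparrow X\setminus P$. By~\eqref{eq:dini},
$d(P_n,P)\le c(X\setminus(P_n\cup Q_n))\to0$.
\end{proof}

\begin{defn}
A \emph{$\cB$-map} is a Borel bijection $\varphi:P\to Q$ between members of
$\cB$ with two properties. First, $P$ has a countable partition into members
of $\cB$, on each of which $\varphi$ is an element of $\Gamma$. Second,
$\varphi$ and $\varphi^{-1}$ send members of $\cB$ to members of $\cB$.
\end{defn}

These maps preserve every $\mu\in K$. They are closed under inversion,
composition, restriction to members of $\cB$, and finite disjoint unions. For
$\cJ$ and $\cP$ the second property follows from the first, by
Lemma~\ref{lem:two-sided}.

\section{Matching and castles}\label{sec:castles}

Throughout this section the system is tame.

\begin{lem}\label{lem:greedy}
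For $P,Q\in\cB$ there are decreasing sequences $P_n\subset P$ and
$Q_n\subset Q$ in $\cB$, and $\cB$-maps $P\setminus P_n\to Q\setminus Q_n$,
such that
\[
 \lim_nc(P_n)\le\max_K(\wh P-\wh Q)_+,\qquad
 \lim_nc(Q_n)\le\max_K(\wh Q-\wh P)_+ .
\]
\end{lem}
\begin{proof}
Enumerate $\Gamma$ as $g_1,g_2,\ldots$ and start with $P_0=P$, $Q_0=Q$. At step
$n$, match $P_{n-1}\cap g_n^{-1}Q_{n-1}$ with its translate by $g_n$, and
remove both sets. No orbit meets both intersections $P_\infty$ and
$Q_\infty$. So an ergodic $\mu\in K$ vanishes on one of them, while
$\mu(P_\infty)-\mu(Q_\infty)=\mu(P)-\mu(Q)$. This gives the two bounds for
$\mu(P_\infty)$ and $\mu(Q_\infty)$. Ergodic decomposition
and~\eqref{eq:dini} finish the proof.
\end{proof}

\begin{lem}\label{lem:split}
Let $P^1,\ldots,P^r,Q\in\cB$ satisfy $\sum_j\wh{P^j}=\wh Q$. There are a
partition $Q=\bigsqcup_jQ^j$ in $\cB$ and $\cB$-maps $P^j\to Q^j$.
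\end{lem}
\begin{proof}
For $\cJ$ and $\cP$, run the preceding procedure through all pairs $(j,g)$,
matching the unused part of $P^j$ into the unused part of $Q$. The final
remainders of the $P^j$ share no orbit with that of $Q$, and their measures add
up to its measure. So all remainders are null. The images $Q^j$ belong to
$\cB$ by Lemma~\ref{lem:two-sided}.

For $\cC$ we follow Glasner and Weiss~\cite{GW}. The comparison
theorem~\cite{GL} says that if $P,Q$ are clopen and $\wh P<\wh Q$ everywhere,
then the pieces of some finite clopen partition of $P$ can be translated
disjointly into $Q$. Discard the empty $P^j$. The others have $\wh{P^j}>0$ by
minimality, so comparison places all but the last of them in $Q$. It remains
to treat nonempty $P,Q$ with $\wh P=\wh Q$.

Fix $a\in P$ and $b\in Q$. Choose a clopen neighbourhood $P'\subset P$ of $a$
of small diameter. The measures are nonatomic, so~\eqref{eq:dini} gives a
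clopen neighbourhood $W\subset Q$ of $b$ with $\wh W<\wh{P'}$. By comparison,
move $P\setminus P'$ into $Q\setminus W$. The unused part $Q'$ of $Q$ contains
$b$, and $\wh{Q'}=\wh{P'}$. Repeat with $Q'$ and $P'$, exchanging the roles at
each step and letting the diameters tend to zero. Together with $a\mapsto b$,
the resulting maps form a homeomorphism $P\to Q$, which is a $\cC$-map.
\end{proof}

A \emph{castle on} $W\in\cB$ consists of finitely many \emph{bases}
$V_a\in\cB$ and $\cB$-maps
$\varphi_{a,1}=\mathrm{id},\varphi_{a,2},\ldots,\varphi_{a,h_a}$ defined on
$V_a$, whose ranges partition $W$. The ranges are the \emph{levels}, and those
with a given $a$ form a \emph{tower}. The \emph{relation} of the castle has the
classes $\{\varphi_{a,l}(x):l\le h_a\}$, $x\in V_a$.

Let $\mathfrak c$ be a castle on $X$, and let $V$ be the union of its bases.
Let $\mathfrak d$ be a castle on $V$, each level of which lies in one base of
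$\mathfrak c$. The \emph{refinement} $\mathfrak c*\mathfrak d$ has the bases of
$\mathfrak d$. Its maps are the compositions $\varphi_{a,l}\psi$, where $\psi$
is a map of $\mathfrak d$ with range in $V_a$. Its levels refine those of
$\mathfrak c$, and its relation contains that of $\mathfrak c$.

\begin{lem}\label{lem:refine}
Let $\mathfrak c$ be a castle on $X$, let $\mathcal F\subset\cB$ and
$F\subset\Gamma$ be finite, and let $\eps>0$. There is a refinement of
$\mathfrak c$, with relation $E$, such that every member of $\mathcal F$ is a
union of levels and $c\{x:Fx\not\subset E(x)\}<\eps$.
\end{lem}
\begin{proof}
Let $\pi:X\to V$ send each point to the base point of its class, and let
$h=\max_ah_a$. For each $g$, the space $X$ has a countable partition in $\cB$,
on each piece of which $\pi(gx)=\gamma\pi(x)$ for a fixed $\gamma\in\Gamma$.
By~\eqref{eq:dini} there is a finite symmetric $F'\subset\Gamma$ with
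$\pi(Fx)\subset F'\pi(x)$ outside a set $N$ with $c(N)<\eps/2$. It suffices to
find a castle $\mathfrak d$ on $V$ whose relation $E_0$ satisfies
\begin{equation}\label{eq:base-cut}
 c\{v\in V:F'v\cap V\not\subset E_0(v)\}<\eps/(2h).
\end{equation}
Indeed, we can then cut its bases so that its levels lie in single bases of
$\mathfrak c$, and so that the levels of $\mathfrak c*\mathfrak d$ refine
$\mathcal F$.

Choose $\eta>0$ with $(|F'|+2)\eta<\eps/(2h)$. For finite $T\subset Y\subset V$ put
\[
 \partial_YT=\{(v,g)\in T\times F':gv\in Y\setminus T\}.
\]
Consider the pairs $(S,U)$, with $S\ni e$ a finite subset of $\Gamma$ and
$U\in\cU$, for which the sets $sU$, $s\in S$, are disjoint. List them as
$(S_n,U_n)$, with each pair repeated infinitely often. Starting from $Y_0=V$,
define
\[
 W_n=\{x\in U_n:S_nx\subset Y_{n-1},\ |\partial_{Y_{n-1}}(S_nx)|<\eta|S_n|\},
 \qquad Y_n=Y_{n-1}\setminus S_nW_n .
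\]
These sets belong to $\cB$, because $\cB$ contains the fixed-point sets.

We claim that $Y=\bigcap_nY_n$ is null. Suppose that $\mu(Y)>0$ for some
$\mu\in K$. By (A), there are finite Borel equivalence relations $R_m$ on $Y$
increasing to $R|_Y$ modulo $\mu$. Invariance of $\mu$ gives
\[
 \int_Y\frac{|\partial_YR_m(v)|}{|R_m(v)|}\,d\mu(v)
 =\int_Y|\{g\in F':gv\in Y\setminus R_m(v)\}|\,d\mu(v)\longrightarrow0 .
\]
So some finite $T\subset Y$, contained in one orbit, has
$|\partial_YT|<\eta|T|$. We have $T=Sx$ with $x\in U$ for some listed pair
$(S,U)$. Also $\partial_{Y_n}T=\partial_YT$ for large $n$. Thus $T$ is removed
at a later occurrence of this pair, which is a contradiction.

By~\eqref{eq:dini}, $c(Y_n)<\eta$ for some $n$. Let $\mathfrak d$ consist of
the towers $S_mW_m$, $m\le n$, and of $Y_n$ as a tower of height one. Consider
the pairs $(v,g)\in V\times F'$ with $gv\in V\setminus E_0(v)$, measured by
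$\mu$ times counting measure. Those with $v\in Y_n$ have measure at most
$|F'|\eta$. Those in which $v$ is removed at a step $m\le n$ and
$gv\in Y_{m-1}$ have measure at most $\eta$, by the definition of $W_m$. For
every other pair, $(gv,g^{-1})$ is of the second kind. The total is at most
$(|F'|+2)\eta$, which proves~\eqref{eq:base-cut}.
\end{proof}

\section{The intertwining}\label{sec:intertwining}

Fix two tame systems, algebras $\cB_1,\cB_2$ of the same kind, and an affine
homeomorphism $H:K_1\to K_2$.

\begin{defn}
A \emph{$\cB$-equivalence} implementing $H$ is a Borel orbit equivalence
$\theta$ between invariant conull sets such that:
\begin{enumerate}
\item $\theta_*\mu=H\mu$ for $\mu\in K_1$, and $\theta(\cB_1)=\cB_2$;
\item for each $g\in\Gamma_1$, the space $X_1$ is a countable union of members
of $\cB_1$, on each of which $\theta g=h\theta$ for some $h\in\Gamma_2$; and
likewise for $\theta^{-1}$.
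\end{enumerate}
\end{defn}

\begin{rem}\label{rem:base}
Let $\theta$ be a Borel bijection of conull sets with $\theta_*\mu=H\mu$. If
$\theta(\cU_1)\subset\cB_2$, then $\theta(\cB_1)\subset\cB_2$. For $\cC$ this is
trivial. In the other two cases, Lemma~\ref{lem:two-sided} gives
$\theta(\cJ_1)\subset\cB_2$, and $\theta$ is an isometry for $d$. In
particular, a $\cC$-equivalence is a $\cJ$-equivalence, and a
$\cJ$-equivalence is a $\cP$-equivalence.
\end{rem}

\begin{thm}\label{thm:intertwine}
If $\Sigma(\cB_1)=\Sigma(\cB_2)\circ H$, then $H$ is implemented by a
$\cB$-equivalence.
\end{thm}
\begin{proof}
Identify $K_1$ with $K_2$ by $H$. Two castles, one on each space, are
\emph{matched} if their towers and levels have the same labels and
corresponding bases have the same function $\wh V_a$.

Let $\mathfrak c^1,\mathfrak c^2$ be matched, and let
$\mathfrak c^1*\mathfrak d^1$ be a refinement. The levels of $\mathfrak d^1$
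partition each base $V_a^1$. Their functions lie in $\Sigma(\cB_2)$ by
hypothesis, so Lemma~\ref{lem:split} partitions $V_a^2$ into sets with the same
functions. Sets corresponding to levels of a single tower of $\mathfrak d^1$
have equal functions, so the same lemma joins them by $\cB_2$-maps. This gives
$\mathfrak d^2$ such that $\mathfrak c^1*\mathfrak d^1$ and
$\mathfrak c^2*\mathfrak d^2$ are matched. The two sides can be exchanged in
this argument.

Start with the trivial castles and apply Lemma~\ref{lem:refine} to the two
sides alternately. We obtain matched castles $\mathfrak c_n^1,\mathfrak c_n^2$,
each refining its predecessor. Every member of $\cU_i$ is eventually a union of
levels. The relations $E_n^i$ increase to the orbit relation $R_i$ on a conull set.

Let $\iota_i(x)$ be the sequence of labels of the levels containing $x$. The
Borel map $\iota_i$ is injective on a conull set, because $\cU_i$ separates
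points. For each $\mu$, the measures $(\iota_1)_*\mu$ and $(\iota_2)_*H\mu$
agree on cylinders, and so are equal. Injective Borel maps have Borel images
and Borel inverses. Hence $\theta=\iota_2^{-1}\iota_1$ is a Borel bijection
$X_1'\to X_2'$ of conull sets, with $\theta_*\mu=H\mu$. It sends each level to
the corresponding level, so $\theta(\cB_1)=\cB_2$ by Remark~\ref{rem:base}.

By the definition of refinement, a map of $\mathfrak c_n^1$ changes the
sequence of labels in the same way as the corresponding map of
$\mathfrak c_n^2$. Thus $\theta$ intertwines these maps. After shrinking the
conull sets, it carries $R_1|_{X_1'}$ onto $R_2|_{X_2'}$. Restrict $\theta$ to
the points $x$ with $\Gamma_1x\subset X_1'$ and $\Gamma_2\theta(x)\subset X_2'$.
It is then an orbit equivalence between invariant conull sets.

Finally fix $g\in\Gamma_1$. The sets $\{x:gx=\psi(x)\}$ cover $X_1$, where
$\psi$ runs over the maps $\varphi_{a,l}\varphi_{a,l'}^{-1}$ of all the
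castles. By (R), each is a countable union of members of $\cB_1$. The map
$\theta\psi\theta^{-1}$ is a $\cB_2$-map, and its pieces pull back to members of
$\cB_1$. Intersecting these two families gives (ii) for $\theta$. The argument
for $\theta^{-1}$ is the same.
\end{proof}

\begin{prop}\label{prop:finitary}
Every $\cJ$-equivalence agrees almost everywhere with a finitary orbit
equivalence. Every finitary orbit equivalence is a $\cJ$-equivalence.
\end{prop}
\begin{proof}
A finitary orbit equivalence preserves null sets and relatively open sets, and
hence Jordan sets. Its cocycles are constant on enough members of $\cU_i$ to
cover a conull set. This proves the second assertion.

Let $\theta:X_1^0\to X_2^0$ be a $\cJ$-equivalence. The images of the members
of $\cU_1$, the preimages of the members of $\cU_2$, and the pieces in (ii) form
a countable family of sets that are open modulo null sets. Discard
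corresponding invariant null sets to make all of them relatively open. Then
$\theta$ is a homeomorphism with locally constant cocycles.

It remains to make the domains $G_\delta$. By Lavrentiev's
theorem~\cite[Theorem~3.9]{Kec}, $\theta$ extends to a homeomorphism
$\tilde\theta:G_1\to G_2$ of $G_\delta$ sets, where $X_i^0$ is dense in $G_i$.
Let $O_{g,h}$ be the largest open subset of $X_1$ such that $\theta g=h\theta$ on
$O_{g,h}\cap X_1^0$. By density, $\tilde\theta g=h\tilde\theta$ on
$O_{g,h}\cap G_1\cap g^{-1}G_1$. Let $G_1'$ be the set of points whose whole
orbit lies in $G_1\cap\bigcap_g\bigcup_hO_{g,h}$. This is an invariant
$G_\delta$ containing $X_1^0$. Define $G_2'$ symmetrically. The $G_\delta$ sets
$G_1'\cap\tilde\theta^{-1}(G_2')$ and $\tilde\theta(G_1')\cap G_2'$ are
invariant and conull, and $\tilde\theta$ is a finitary orbit equivalence
between them.
\end{proof}

\begin{prop}\label{prop:pairs}
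A $\cP$-equivalence implementing $H$ induces an isomorphism of the completed
pairs implementing $H$.
\end{prop}
\begin{proof}
The orbit equivalence $\theta$ induces trace-preserving isomorphisms
$L(R_1,\mu)\to L(R_2,H\mu)$. Let $\Theta$ be their product. A continuous
function is a uniform limit of step functions over $\cJ_1$, so
$\Theta(\mathrm C(X_1))\subset D^{K_2}$. For $g\in\Gamma_1$, choose a countable
partition $(P_j)$ in $\cP_1$ with $\theta g=h_j\theta$ on $P_j$. Then
\[
 \Theta(u_g)=\sum_ju_{h_j}1_{\theta(P_j)} .
\]
The partial sums are partial isometries in $A^{K_2}$. They converge in
$\norm\cdot_{2,K_2}$ by~\eqref{eq:dini}. Thus $\Theta$ maps the first completed
pair into the second, and symmetry gives equality.
\end{proof}

\section{The range of the invariant}\label{sec:range}

For a tame system, let $\mathcal A(K)$ be the set of $f\in\Aff(K)$ such that
$0\le f\le1$ and
\[
 n(\mu)f(\mu)\in\Z\qquad\text{for every ergodic }\mu\in K\text{ with }n(\mu)<\infty .
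\]
Clearly $\Sigma(\cJ)\subset\Sigma(\cP)\subset\mathcal A(K)$.

\begin{lem}\label{lem:dense}
The set $\Sigma(\cJ)$ is uniformly dense in $\mathcal A(K)$.
\end{lem}
\begin{proof}
Let $f\in\mathcal A(K)$ and $\eps>0$. The restrictions of weak* continuous
functionals are dense in $\Aff(K)$. So there is a real $\phi\in\mathrm C(X)$
with $|\mu(\phi)-f(\mu)|<\eps$ on $K$. Let $\Omega_h$ be the compact set of
measures $h^{-1}(\delta_{x_1}+\cdots+\delta_{x_h})$. A measure
$\nu\in\Omega_h\cap K$ has the form $\sum_j(k_jn(\nu_j)/h)\nu_j$, where the
$k_j$ are integers and the $\nu_j\in K$ are ergodic. Hence
$f(\nu)\in h^{-1}\Z$. It follows that $K$ lies in the open set
$O\subset\Prob(X)$ defined by the conditions
\[
 -\eps<\nu(\phi)<1+\eps,\qquad
 \dist(\nu(\phi),h^{-1}\Z)<\eps\ \text{ whenever }h\le1/\eps\text{ and }\nu\in\Omega_h .
\]
For $\nu\in O\cap\Omega_h$, with $h$ arbitrary, some integer $0\le k\le h$
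satisfies $|k/h-\nu(\phi)|<\eps$.

By Lemma~\ref{lem:refine}, choose $\cJ$-castles with relations $E_n$ such that
$\phi$ oscillates by less than $\eps$ on each level, and
$c\{x:gx\notin E_n(x)\}\to0$ for each $g$. Let $m_n(x)$ be the uniform measure
on $E_n(x)$. We claim that
\begin{equation}\label{eq:good-classes}
 c\{x:m_n(x)\notin O\}\longrightarrow0 .
\end{equation}
Otherwise there are $\mu_n\in K$ such that the laws $\rho_n$ of $m_n$ under
$\mu_n$ have a cluster point $\rho$ with $\rho(O)<1$. The barycentre of
$\rho_n$ is $\mu_n$, so that of $\rho$ lies in $K$. Moreover,
\[
 \int\norm{g_*m_n(x)-m_n(x)}\,d\mu_n(x)=2\mu_n\{x:gx\notin E_n(x)\}\longrightarrow0 .
\]
So $\rho$ is carried by $M_\Gamma(X)$, and therefore by $K\subset O$. This
contradiction proves~\eqref{eq:good-classes}.

Fix $n$ for which the quantity in~\eqref{eq:good-classes} is less than
$\eps/(1+\norm\phi)$. In each tower having a class with $m_n(x)\in O$, choose
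$k$ as above and select $k$ levels. Let $P$ be the union of the selected
levels. On every class of these towers, the averages of $1_P$ and $\phi$ differ
by less than $2\eps$. The other towers contribute at most $\eps$ to
$|\mu(P)-\mu(\phi)|$. Hence $\|\wh P-f\|\le4\eps$.
\end{proof}

\begin{prop}\label{prop:rangeP}
$\Sigma(\cP)=\mathcal A(K)$.
\end{prop}
\begin{proof}
Given $f\in\mathcal A(K)$, choose $P_n\in\cJ$ with $\|\wh P_n-f\|<2^{-n}$. We
construct $Q_n\in\cP$ with $\wh Q_n=\wh P_n$, starting from $Q_1=P_1$.
Lemma~\ref{lem:greedy} gives $P'\subset P_{n+1}$ and $Q'\subset Q_n$ with
$\wh{P'}=\wh{Q'}$, such that $c(P_{n+1}\setminus P')$ and $c(Q_n\setminus Q')$
are less than $2^{1-n}$. Lemma~\ref{lem:split} gives a $\cP$-map
$\psi:X\setminus P'\to X\setminus Q'$. Put
$Q_{n+1}=Q'\cup\psi(P_{n+1}\setminus P')$. Then $d(Q_n,Q_{n+1})\le2^{2-n}$. The
limit $Q\in\cP$ has $\wh Q=f$.
\end{proof}

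A $d$-limit of Jordan sets need not be a Jordan set. To remain in $\cJ$ we
approximate a set and its complement from inside.

\begin{prop}\label{prop:rangeJ}
If the measures in $K$ are nonatomic and have a common support, then
\[
 \Sigma(\cJ)=\{0,1\}\cup\{f\in\Aff(K):0<f<1\text{ everywhere}\}.
\]
\end{prop}
\begin{proof}
An open set has positive measure for all $\mu\in K$ or for none. This gives
the inclusion from left to right.

We first note that if $W\in\cJ$ and $g\in\Aff(K)$ satisfy $0<g\le\wh W$, then for
every $\eta>0$ there is a Jordan set $P\subset W$ with $g-\eta<\wh P<g$. Indeed,
take $0<\delta<\min(\eta/3,\min g)$. Lemma~\ref{lem:dense}, applied to
$g-\delta$, gives $P_0\in\cJ$ with $g-2\delta<\wh P_0<g$. By
Lemma~\ref{lem:greedy}, we can move $P_0$ into $W$, losing less than $\delta$
in each measure.

Now let $0<f<1$ and start with $P_0=Q_0=\varnothing$. Suppose that $P_n,Q_n$ are
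disjoint Jordan sets with $\wh P_n<f$ and $\wh Q_n<1-f$. Apply the observation
to $W=X\setminus(P_n\cup Q_n)$ and $g=f-\wh P_n$. This enlarges $P_n$ to
$P_{n+1}$ with $f-2^{-n}<\wh P_{n+1}<f$. Next apply it to
$W=X\setminus(P_{n+1}\cup Q_n)$ and $g=1-f-\wh Q_n$. This enlarges $Q_n$ to
$Q_{n+1}$ with $1-f-2^{-n}<\wh Q_{n+1}<1-f$. The unions $P=\bigcup_nP_n$ and
$\bigcup_nQ_n$ are complementary modulo a null set. So $P\in\cJ$ by
Lemma~\ref{lem:two-sided}, and $\wh P=f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
An isomorphism implementing $H$ identifies the GNS closures $L(R_1,\mu)$ and
$L(R_2,H\mu)$. For ergodic $\mu$ the first has dimension $n(\mu)^2$ if
$n(\mu)<\infty$, and infinite dimension otherwise. So $H$ preserves $n$.
Conversely, if $H$ preserves $n$, then $\Sigma(\cP_1)=\Sigma(\cP_2)\circ H$ by
Proposition~\ref{prop:rangeP}. Theorem~\ref{thm:intertwine} and
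Proposition~\ref{prop:pairs} now give (i). The equivalence in (ii) follows from
Theorem~\ref{thm:intertwine} and Proposition~\ref{prop:finitary}. Its last
assertion follows from Proposition~\ref{prop:rangeJ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The systems are tame, and their invariant measures are nonatomic with full
support. In particular, conull sets are dense. Apply
Theorem~\ref{thm:general}(ii). The resulting map is a $\cP$-equivalence by
Proposition~\ref{prop:finitary} and Remark~\ref{rem:base}, so
Proposition~\ref{prop:pairs} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cantor}]
Every metrizable Choquet simplex is the simplex of a Cantor minimal
$\Z$-system~\cite{Dow}, so Theorem~\ref{thm:main} gives sufficiency. Conversely,
a finitary orbit equivalence with a Cantor system provides a zero-dimensional
conull set $X^0$. Any two disjoint closed subsets of $X$ can be separated by a
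closed set that misses $X^0$~\cite[Theorem~1.2.11]{Eng}. This is the small
boundary property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GPS}]
Let $H$ be induced by the given homeomorphism. Then
$\Sigma(\cC_1)=\Sigma(\cC_2)\circ H$, so there is a $\cC$-equivalence $\theta$.
The measures have full support, so $\theta$ induces an isomorphism of the
algebras of actual clopen sets. By Stone duality, $\theta$ agrees almost
everywhere with a homeomorphism $X_1\to X_2$. The finitary orbit equivalence
given by Proposition~\ref{prop:finitary} is continuous and agrees with this
homeomorphism on a dense set. It is therefore a restriction of it.
\end{proof}

\begin{rem}
The two classifications in Theorem~\ref{thm:general} differ. A disjoint union
of two odometers has the same completed pair as a Cantor minimal system with
two ergodic measures. They are not finitarily orbit equivalent, since only the
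first has a Jordan set of measure one for one ergodic measure and zero for the
other.
\end{rem}

\section{Rigidity without small boundaries}\label{sec:rigid}

Let $\Gamma$ be countably infinite and amenable. Fix an integer-valued length
function on $\Gamma$ with finite balls $B_r=\{g:|g|\le r\}$, and use the
right-invariant distance $|\gamma'\gamma^{-1}|$. The $r$-ball about $\gamma$ is
$B_r\gamma$, and we write $E^{+r}=B_rE$. Fix a left F\o lner sequence
$(\Phi_i)$. For a compact metric space $L$, the group acts on $L^\Gamma$ by
$(\gamma x)(h)=x(h\gamma)$. We refer to the elements of $\Gamma$ as
\emph{sites}.

\subsection{Flexible subshifts}

\begin{defn}
A nonempty closed invariant set $Y\subset L^\Gamma$ is \emph{$r$-flexible} if:
\begin{enumerate}
\item[(F1)] a configuration lies in $Y$ whenever, on each $r$-ball, it agrees
with some element of $Y$;
\item[(F2)] for $x,y\in Y$ and $E\subset\Gamma$, some $z\in Y$ equals $y$ on $E$
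and equals $x$ off $E^{+r}$;
\item[(F3)] if $x,y\in Y$ agree off a finite set $E$, they are joined by a path
in $Y$ that is constant off $E^{+r}$.
\end{enumerate}
\end{defn}

These conditions persist when $r$ is increased, and they pass to finite
products. By compactness, it suffices to check (F2) for finite $E$.

Let $G$ be the complete graph on five vertices, regarded as a compact
$1$-complex. The \emph{carrier} of a point of $G$ is the vertex set of the
smallest cell containing it. For $g\ne e$ and $t\ge0$, let $C(g,t)$ be the set of
$x\in G^\Gamma$ with the following two properties. For every $\gamma$, the
carriers of $x(\gamma)$ and $x(g\gamma)$ are disjoint. The sites at which $x$ is
not a vertex are more than $2t$ apart. This set is closed and invariant, and
$g$ fixes none of its points.

\begin{lem}\label{lem:colour}
The subshift $C(g,t)$ is $(|g|+2t)$-flexible.
\end{lem}
\begin{proof}
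Each constraint involves two sites at distance at most $|g|+2t$, which gives
(F1). A site $\gamma$ has at most two neighbours $g^{\pm1}\gamma$, whose carriers
exclude at most four vertices. So any set of unassigned sites can be filled
with vertices, one at a time. This gives nonemptiness and (F2).

For (F3), first slide each nonvertex value of $x$ and of $y$ in $E^{+2t}$ to an
endpoint of its edge, making the same choice for both off $E$. A single site of
$E$ can now be moved along an edge to any vertex outside the carriers of its
neighbours. Move the sites of $E$ in $x$, in turn, to vertices that avoid both
the current carriers and the $y$-carriers of their neighbours. Again at most
four vertices are excluded. Then move these sites in turn to their values in $y$.
\end{proof}

Given $w\in L^\Gamma$ and $k\ge0$, an \emph{occurrence} of $w|_{B_k}$ in $x$ is a
site $\gamma$ with $(\gamma x)|_{B_k}=w|_{B_k}$.

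\begin{lem}\label{lem:syndetic}
Let $Y$ be $r$-flexible, let $w\in Y$, and let $k\ge0$. For all sufficiently
large $s$, the set
\[
 Y'=\{x\in Y:\text{every $s$-ball contains an occurrence of }w|_{B_k}\text{ in }x\}
\]
is $r'$-flexible for some $r'$.
\end{lem}
\begin{proof}
Put $q=2k+2r$ and $u=q+k+r$. Choose $g\in\Gamma$ with $|g|>2u+2r$. Let $M$ be a
maximal set of sites that are more than $|g|+2u+2r$ apart, and put $M'=gM$.
Then $M$ and $M'$ are more than $2u+2r$ apart. Let $s\ge2|g|+2u+2r+q$, so that
every site is within $s-q$ of $M$ and within $s-q$ of $M'$.

By (F2) and (F3), we can create an occurrence at $\gamma$ by a path in $Y$ that
is constant off $B_{k+2r}\gamma$. This does not affect occurrences at distance
more than $q$ from $\gamma$. To \emph{enrich} $x\in Y$ on a finite set $W$, visit
the sites of $W$ in turn. At each site with no occurrence within distance $q$,
create one. The resulting path is constant off $W^{+q}$ and never destroys an
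occurrence. At its end, every site of $W$ is within $q$ of an occurrence.
Enriching on larger and larger sets shows that $Y'\ne\varnothing$. The set $Y'$
is closed and invariant, and it satisfies (F1) with radius $\max(r,s+k)$.

\medskip\noindent\emph{Gluing.}
Let $x,y\in Y'$, let $E$ be finite, and put $a=s+k+q$. Choose $z\in Y$ equal to
$y$ on $E^{+a}$ and to $x$ off $E^{+(a+r)}$. Enrich it on
$W=E^{+(a+r+s+k)}\setminus E^{+q}$, which does not change it on $E$. An $s$-ball
centred in $W$ now contains an occurrence. One centred in $E^{+q}$ retains an
occurrence from $y$, and any other retains one from $x$. This proves (F2).

\medskip\noindent\emph{Paths.}
Let $x,y\in Y'$ agree off a finite set $E$. Put $E_1=E^{+3q}$ and
$W=E_1^{+(2u+2r+2s+k)}$. First enrich both configurations on
$W\setminus E^{+2q}$, making the same changes in each. This is possible because
they agree on $B_{2q}\gamma$ for each site $\gamma$ visited. They therefore need
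a new occurrence at the same sites, and by (F1) a path that creates it in one
can be copied to the other. Then enrich them separately on $E^{+2q}$. These
paths stay in $Y'$. We may thus assume that $x$ and $y$ agree off $E_1$, and
that each has an occurrence within $q$ of every site of $W$.

Let $U$ be the union of those $u$-balls centred in $M$ that meet $E_1$. Choose
$z\in Y$ equal to $x$ on $U$ and to $y$ off $U^{+r}$. The other $u$-balls centred
in $M$ miss both $E_1$ and $U^{+r}$. Hence $z=x$ on $M^{+u}$, and $z=x=y$ off
$E_1^{+(2u+r)}$. By (F3) there are paths in $Y$ from $x$ to $z$ and from $z$ to
$y$, both constant off $E_2=E_1^{+(2u+2r)}$. The first is constant on
$M^{+(q+k)}$. The second is constant off $U^{+2r}$, and hence on
$(M')^{+(q+k)}$.

Consider the first path and a ball $B_s\gamma$. If $B_{s+k}\gamma$ misses $E_2$,
an occurrence of $x$ in the ball persists along the path. Otherwise choose a
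site of $M$ within $s-q$ of $\gamma$. It lies in $W$, so $x$ has an occurrence
within $q$ of it. This occurrence lies in $B_s\gamma$ and persists along the
path. So the first path lies in $Y'$. The same argument with $y$ and $M'$
applies to the second path. All the paths used are constant off a neighbourhood
of $E$ whose radius is independent of $x,y,E$. This proves (F3).
\end{proof}

\subsection{The construction}

Let $L_0$ be a point or the Hilbert cube, and put $Y_0=L_0^\Gamma$ and
$r_0=k_0=s_0=0$. Enumerate $\Gamma\setminus\{e\}$ as $g_1,g_2,\ldots$, and fix any
integers $t_n\ge0$. We construct $r_n$-flexible subshifts
$Y_n\subset(L_0\times G^n)^\Gamma$, with $r_n,k_n,s_n$ nondecreasing. The factors
of the alphabet are called \emph{layers} $0,\ldots,n$.

Given $Y_{n-1}$, the product $\wh Y_n=Y_{n-1}\times C(g_n,t_n)$ is
$\rho_n$-flexible for some $\rho_n$. By compactness and (F2), there are
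$w_n\in\wh Y_n$ and $k_n$ with the following property. Every pattern of $\wh Y_n$
on $B_n$ is within $1/n$, at each site and in each layer, of a pattern
appearing in $w_n|_{B_{k_n}}$. Put
\[
 b_n=k_n+\rho_n+2(s_{n-1}+k_{n-1}),\qquad c_n=n+4r_{n-1},
\]
and choose $\ell_n\ge k_n+\rho_n$ such that
\begin{equation}\label{eq:sparse}
 |B_{b_n+c_n}|\le2^{-n-1}|B_{\ell_n}| .
\end{equation}
Apply Lemma~\ref{lem:syndetic} to $\wh Y_n$, $w_n$, and $k_n$, with some
$s_n\ge2\ell_n$. This defines $Y_n\subset\wh Y_n$ and $r_n$.

Let $X\subset(L_0\times G^{\mathbb N})^\Gamma$ consist of the configurations $x$
whose restriction $x^{(n)}$ to the layers $0,\ldots,n$ lies in $Y_n$ for every
$n$. It is nonempty and compact. The action is free, because $g_n$ moves layer
$n$ of every point. It is minimal, because every point contains every pattern
$w_n|_{B_{k_n}}$.

The next lemma shows that the constraints beyond stage $n$ can be met on a
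small set of sites.

\begin{lem}\label{lem:frozen}
For $n\ge0$ and finite $\Phi\subset\Gamma$, there are $x^0\in X$ and
$Z\subset\Gamma$ with
\[
 |Z^{+(n+4r_n)}\cap\Phi|\le2^{-n-1}|\Phi|
\]
and with the following property. If $y\in Y_n$ agrees with $(x^0)^{(n)}$ on $Z$,
then replacing the layers $0,\ldots,n$ of $x^0$ by $y$ gives a point of $X$.
\end{lem}
\begin{proof}
For $m>n$, let $M_m$ be a maximal set of sites more than $2\ell_m$ apart. Every
$s_m$-ball meets it. Its left translates by $B_{\ell_m}$ are disjoint.
By~\eqref{eq:sparse}, a left-invariant mean therefore gives
$M_m^{+(b_m+c_m)}$ mass at most $2^{-m-1}$. Averaging over right translates, we
may replace $M_m$ by one of them so that
\[
 |M_m^{+(b_m+c_m)}\cap\Phi|\le2^{-m-1}|\Phi| .
\]
Put $Z=\bigcup_{m>n}M_m^{+b_m}$. Since $c_m\ge n+4r_n$, the estimate follows.

Choose any $x_n\in Y_n$. Given $x_{m-1}\in Y_{m-1}$, add any layer from
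$C(g_m,t_m)$, and use (F2) to create an occurrence of $w_m|_{B_{k_m}}$ at each
site of $M_m$. These changes take place in disjoint balls of radius
$k_m+\rho_m$, and they produce $x_m\in Y_m$. Let $x^0\in X$ be a cluster point of
the $x_m$, extended arbitrarily to the remaining layers.

Let $x'$ be obtained from $x^0$ and $y$ as in the statement. It suffices to find,
for each $m>n$ and each $\gamma$, an occurrence of $w_m|_{B_{k_m}}$ in
$(x')^{(m)}$ inside $B_{s_m}\gamma$. Take $a\in M_m\cap B_{s_m}\gamma$. Suppose
first that $B_{k_m}a$ misses $M_l^{+(k_l+\rho_l)}$ for all $l>m$. Then $a$ is an
occurrence for $x^0$, and also for $x'$, since $B_{k_m}a\subset Z$. Otherwise
$B_{s_m+k_m}\gamma\subset M_l^{+b_l}\subset Z$ for some $l>m$. On this ball $x'$
agrees with $x^0\in X$, which has the required occurrence.
\end{proof}

A \emph{cylinder function} on $X$ is a continuous function of finitely many
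layers at finitely many sites. Such functions are norm dense in $\mathrm C(X)$.

\begin{lem}\label{lem:cube}
Let $f:X\to[0,1]^m$ be a cylinder function and let $0<\eta<1$. There is $N$ such
that the following holds for $\Phi=\Phi_i$ and all large $i$. There are
$x^0\in X$ and disjoint sets $T_1,\ldots,T_J\subset\Phi$ with
\[
 1/\eta\le|T_j|\le N,\qquad\sum_j|T_j|\ge(1-\eta)|\Phi| ,
\]
such that any $y_1,\ldots,y_J\in X$ admit a continuous map $x:[0,1]^J\to X$
satisfying, for $\gamma\in T_j$,
\[
 f(\gamma x(t))=f(\gamma x^0)\ \text{ if }t_j=0,\qquad
 f(\gamma x(t))=f(\gamma y_j)\ \text{ if }t_j=1 .
\]
\end{lem}
\begin{proof}
Put $\zeta=\eta/4$. Choose $n$ so that $2^{-n-1}\le\zeta$ and $f$ depends only on
the layers $0,\ldots,n$ on $B_n$. Put $r=r_n$ and $c=n+4r$. By~\cite{DHZ},
$\Gamma$ can be partitioned into right translates of finitely many finite sets
with any prescribed degree of left invariance. Choose such a tiling in which
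every tile $T$ satisfies
\[
 |T|\ge\zeta^{-2},\qquad|\{\gamma:B_c\gamma\subset T\}|\ge(1-\zeta)|T| .
\]
Let $N$ be the largest size of a tile. For large $i$, the tiles contained in
$\Phi$ cover at least $(1-\zeta)|\Phi|$ sites.

Take $x^0$ and $Z$ from Lemma~\ref{lem:frozen}. For each tile $T\subset\Phi$, form
the set $\{\gamma:B_c\gamma\subset T\setminus Z\}$. Let $T_1,\ldots,T_J$ be those
of these sets that have at least $1/\zeta$ elements. Sites of $\Phi$ are lost in
four ways: in tiles not contained in $\Phi$, near tile boundaries, near $Z$, and
in discarded sets. Each way costs at most $\zeta|\Phi|$.

By (F2) and (F3), there is a path in $Y_n$, constant off $T_j^{+(n+2r)}$, from
$(x^0)^{(n)}$ to a configuration equal to $y_j^{(n)}$ on $T_j^{+n}$. An $r$-ball
meeting $T_j^{+(n+2r)}$ lies in the tile containing $T_j$, so it meets only one
of these supports. By (F1), the paths can be run independently, with parameters
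$t_j$, inside $Y_n$. Their supports miss $Z$. Adding the higher layers of $x^0$
gives $x(t)\in X$.
\end{proof}

\subsection{Projections and invariant measures}

\begin{prop}\label{prop:projectionless}
The only projections in $D^u$ are $0$ and $1$.
\end{prop}
\begin{proof}
Suppose that $p$ is another projection. It is represented by a Borel indicator
function~\cite[Lemma~6.1]{TC}. Averaging two invariant measures, we find $\mu$
with $\delta=\min(\mu(p),1-\mu(p))>0$. Put $\eps=\delta/80$ and $\eta=\delta/4$.
Choose a cylinder function $f:X\to[0,1]$ with $\sup_\nu\nu(|f-p|)<\eps$, where
$\nu$ runs over $M_\Gamma(X)$. Let $N$ be given by Lemma~\ref{lem:cube}. Put
$\eps'=\min(\eps,1/(4N))$, and choose a continuous $f':X\to[0,1]$ with
$\sup_\nu\nu(|f'-p|)<\eps'$.

Cluster points of empirical measures along $(\Phi_i)$ are invariant. So for
$\Phi=\Phi_i$ with $i$ large, every $x\in X$ satisfies
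\begin{equation}\label{eq:averages}
 \sum_{\gamma\in\Phi}|f-f'|(\gamma x)<2\eps|\Phi|,\qquad
 \sum_{\gamma\in\Phi}\dist(f'(\gamma x),\{0,1\})<\eps'|\Phi| .
\end{equation}
Take $x^0$ and the $T_j$ from Lemma~\ref{lem:cube}. Let $\sigma(\gamma)$ be a
point of $\{0,1\}$ nearest to $f'(\gamma x^0)$, and define
\[
 \alpha_j(x)=\sum_{\gamma\in T_j}|f(\gamma x)-\sigma(\gamma)|,\qquad
 \beta_j(x)=\sum_{\gamma\in T_j}|f'(\gamma x)-\sigma(\gamma)| .
\]
By~\eqref{eq:averages},
\begin{equation}\label{eq:alpha-beta}
 \sum_j\alpha_j(x^0)\le3\eps|\Phi|,\qquad
 \sum_j|\alpha_j(x)-\beta_j(x)|\le2\eps|\Phi|\quad(x\in X).
\end{equation}
Since $\int\alpha_j\,d\mu\ge(\delta-\eps)|T_j|$, there is $y_j\in X$ with
$\alpha_j(y_j)\ge\frac34\delta|T_j|$. Let $x(t)$ be the corresponding family.
Since $\delta|T_j|/4\ge1$, we can choose $\lambda_j\in\Z+\frac12$ with
\[
 \tfrac14\delta|T_j|\le\lambda_j\le\tfrac12\delta|T_j| .
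\]

Consider the self-map of $[0,1]^J$ whose $j$th coordinate is
$t_j-\beta_j(x(t))+\lambda_j$, truncated to $[0,1]$. By Brouwer's theorem it has
a fixed point $t$. Put $x=x(t)$. Each $j$ satisfies one of the following:
\begin{enumerate}
\item $\beta_j(x)=\lambda_j$;
\item $t_j=0$ and $\beta_j(x)>\lambda_j$;
\item $t_j=1$ and $\beta_j(x)<\lambda_j$.
\end{enumerate}
In case (ii) we have $\alpha_j(x)=\alpha_j(x^0)$, and in case (iii) we have
$\alpha_j(x)=\alpha_j(y_j)$. In both cases,
\[
 \tfrac14\delta|T_j|\le\alpha_j(x^0)+|\alpha_j(x)-\beta_j(x)| .
\]
By~\eqref{eq:alpha-beta}, the sets $T_j$ of these two kinds have total size at
most $20\eps|\Phi|/\delta=|\Phi|/4$. As $\eta\le1/8$, case (i) holds for at least
$|\Phi|/(2N)$ indices. For each of them,
\[
 \sum_{\gamma\in T_j}\dist(f'(\gamma x),\{0,1\})\ge\dist(\beta_j(x),\Z)=\tfrac12 .
\]
The second sum in~\eqref{eq:averages} is therefore at least $|\Phi|/(4N)$. This
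contradicts the choice of $\eps'$.
\end{proof}

\begin{prop}\label{prop:poulsen}
The simplex $M_\Gamma(X)$ is the Poulsen simplex.
\end{prop}
\begin{proof}
It is not a singleton, since otherwise $D^u$ would be a diffuse von Neumann
algebra, contrary to Proposition~\ref{prop:projectionless}. By~\cite{LOS} it
suffices to prove that the ergodic measures are dense.

Fix an invariant $\mu$, a cylinder function $f=(f_1,\ldots,f_m)$ with values in
$[0,1]^m$, and $0<\eta<1$. Take $N$ from Lemma~\ref{lem:cube}, and a finite set
$S\subset\Gamma$ with $|S|\ge N/\eta^2$. Put
\[
 \Psi(x)=\sum_{l=1}^m\Bigl|\frac1{|S|}\sum_{s\in S}f_l(sx)-\mu(f_l)\Bigr| .
\]
For large $i$, apply the lemma to $\Phi=\Phi_i$, and choose the $y_j$
independently with law $\mu$. Set $\xi_l(\gamma)=f_l(\gamma y_j)-\mu(f_l)$ for
$\gamma\in T_j$, and $\xi_l=0$ off $\bigcup_jT_j$. These variables are centred,
bounded by one, and independent between different $T_j$. Hence
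\[
 \mathbb E\Bigl|\sum_{s\in S}\xi_l(s\gamma)\Bigr|^2\le\sum_j|S\gamma\cap T_j|^2
 \le N|S|\le\eta^2|S|^2 .
\]
So the $y_j$ can be fixed in such a way that
$\sum_l\bigl||S|^{-1}\sum_s\xi_l(s\gamma)\bigr|$ has average at most $m\eta$ over
$\gamma\in\Phi$. For large $i$ and each $s\in S$, at most $2\eta|\Phi|$ sites
$\gamma\in\Phi$ have $s\gamma\notin\bigcup_jT_j$. Thus $x=x(1,\ldots,1)$ satisfies
\[
 |\Phi|^{-1}\sum_{\gamma\in\Phi}\Psi(\gamma x)\le3m\eta .
\]
Letting $i\to\infty$ gives an invariant $\nu$ with $\nu(\Psi)\le3m\eta$. By ergodic
decomposition we may take $\nu$ ergodic. Then
$\sum_l|\nu(f_l)-\mu(f_l)|\le\nu(\Psi)\le3m\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The action is free and minimal, and
Propositions~\ref{prop:projectionless} and~\ref{prop:poulsen} apply.

Suppose that $L_0$ is the Hilbert cube. By Lemma~\ref{lem:frozen} with $n=0$,
layer $0$ of a suitable point can be changed arbitrarily on at least half of
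$\Phi_i$ without leaving $X$. For every $k$, this gives cubes of dimension at
least $k|\Phi_i|/2$ in $X$, parametrized by the first $k$ coordinates of $L_0$ at
these sites. Lebesgue's covering lemma, as in~\cite[Section~3]{LW}, shows that
the mean dimension is at least $k/2$. It is therefore infinite.

Suppose that $L_0$ is a point. A configuration in $C(g_m,t_m)$ has at most
$|E^{+t_m}|/|B_{t_m}|$ nonvertex values on a finite set $E$. So restriction to
the layers $0,\ldots,n$ on $\Phi_i^{+n}$ maps $X$ into a complex of dimension at
most
\[
 \sum_{m\le n}|\Phi_i^{+(n+t_m)}|/|B_{t_m}| .
\]
The fibres of this map, and their translates by $\Phi_i$, have small diameter
when $n$ is large, uniformly in $i$. Hence the mean dimension is at most
$\sum_m1/|B_{t_m}|$. This can be made as small as we wish.

By~\cite[Proposition~6.9]{TC}, which does not assume small boundaries, the
normalizer quotient is the group of orbit-preserving Borel bijections $T$ for
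which each set $\{x:Tx=gx\}$ has its indicator in $D^u$. These sets are now null
or conull. So $T$ is a single element of $\Gamma$, which is unique by freeness.

Similarly, for a uniform measure orbit equivalence $\theta$, the sets
$\{x:\theta(gx)=h\theta(x)\}$ have their indicators in $D^u$ by definition. For
each $g$, exactly one of them is conull; call its index $\alpha(g)$. The map
$\alpha$ is a bijective homomorphism, because both actions are free and $\theta$
maps orbits bijectively onto orbits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:continuum}]
For each countably infinite abelian group, take the action of infinite mean
dimension from Theorem~\ref{thm:rigid}. Its completed pair is a uniform Cartan
pair~\cite[Propositions~2.5 and~2.6]{TC}. Vaccaro~\cite[Theorem~1]{Vac} proved
that crossed products of free minimal actions of countably infinite abelian
groups have uniform property Gamma. They are also separable and nuclear.
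By~\cite[Theorem~C]{CCEGSTW}, the uniform tracial completion of such an algebra
is the hyperfinite model over its trace simplex, which here is the Poulsen
simplex. The normalizer quotient is a conjugacy invariant, and there are
continuum many isomorphism classes of countably infinite abelian groups.
\end{proof}

\end{document}
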